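\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\FB}{\mathfrak F}
\newcommand{\Hs}{\mathcal H^{N-1}}
\newcommand{\dd}{\mathsf d}
\newcommand{\ee}{\mathsf e}
\newcommand{\jj}{\mathbf j}
\newcommand{\Ex}{\mathsf E}
\newcommand{\dist}{\operatorname{dist}}

\title{Fractal free boundaries in nonvariational\\ singular elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the size of the free boundary of minimal solutions to $F(D^2u)=\gamma u^{\gamma-1}\chi_{\{u>0\}}$, $0<\gamma<1$, when $F$ is only assumed to be uniformly elliptic. Ara\'ujo and Teixeira obtained locally finite $\Hs$ measure under an asymptotic concavity condition on $F$. We remove this condition for almost every vertical translate of the boundary datum. We then show that it cannot be removed for all data. For every $\gamma$ and all large $N$, we construct minimal solutions whose free boundary is a Cantor set of dimension arbitrarily close to $N-\frac1{2-\gamma}>N-1$.
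\end{abstract}

\section{Introduction}

This paper concerns the free boundary $\FB(u)=\partial\{u>0\}\cap\Omega$ in the singular absorption problem
\begin{equation}\label{main}
\left\{\begin{array}{rcll}
F(D^2u)&=&\gamma u^{\gamma-1}&\text{in }\{u>0\}\cap\Omega,\\
u=|\nabla u|&=&0&\text{on }\FB(u),\\
u&=&f&\text{on }\partial\Omega.
\end{array}\right.
\end{equation}
Here $\Omega\subset\R^N$ is a smooth bounded domain, $0<\gamma<1$, $f$ is a positive $C^2$ datum, and $F$ is uniformly elliptic with $F(0)=0$. The equation models a reactant consumed inside a porous catalyst.

For the Laplacian, the free boundary of an energy minimizer has locally finite $\Hs$ measure and is regular almost everywhere, by Phillips \cite{P} and Alt and Phillips \cite{AP}. Measure estimates and rectifiability for the $p$-Laplacian are proved in \cite{ATU,T}. The fully nonlinear theory was developed by Ara\'ujo and Teixeira \cite{AT}. They construct a minimal solution and show, for every $F$, that it grows like $\dist(\cdot,\FB)^{2/(2-\gamma)}$. Under the additional hypothesis
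\begin{equation}\label{AC}\tag{AC}
F(M)\le \operatorname{Tr}(AM)+C\quad\text{for all $M$, with a fixed matrix }A>0,
\end{equation}
they obtain that $\FB$ has locally finite $\Hs$ measure and that its reduced part has full measure. Wu and Yu \cite{WY} study the regular part of the free boundary for convex $F$ and $1<\gamma<2$. Zahl \cite{Z} proves that flat free boundaries are smooth for a class of smooth nonconvex operators when $\gamma>2/3$, and proposes the singular set as the next object of study.

We decide whether the Hausdorff estimate survives without \eqref{AC}. Our first result, Theorem \ref{generic}, says that it does for almost every datum. If $u^t$ is the minimal solution with datum $f+t$, then for every $F$, $N$ and $\gamma$,
$$
\Hs(\FB(u^t))<\infty\quad\text{and}\quad \Hs\big(\FB(u^t)\setminus\partial_{\rm red}\{u^t>0\}\big)=0\qquad\text{for a.e. }t>0.
$$
The proof is short. It uses the separation of free boundaries along a monotone family, an idea from the theory of generic regularity \cite{FRS,FY}.

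Our principal result, Theorem \ref{counter}, says that the estimate is false for general data, even at the level of dimension. Let
\begin{equation}\label{dim}
N\ge\frac{10^6}{\gamma^2(1-\gamma)}\qquad\text{and}\qquad N-1<\mathfrak s<N-\frac1{2-\gamma}.
\end{equation}
There are a uniformly elliptic $F$, a ball $\Omega$ and a smooth positive $f$ for which the free boundary of the minimal solution is a Cantor set with
$$
\dim_{\mathcal H}\FB>\mathfrak s .
$$

As in the work of Nadirashvili and Vl\u adu\c t \cite{NV}, we build the function first and then recover $F$ from the fact that differences of its Hessians are indefinite. Chu \cite{Chu} has recently produced $C^{1,1}$ solutions of $F(D^2u)=0$ with singular sets of dimension up to $N$. The present problem has two further constraints. The large set must be the zero set of a nonnegative function. Also, \eqref{main} has no comparison principle, so we must prove that our solution is the minimal one.

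The bound on $N$ in \eqref{dim} is not optimized. Our operators are Lipschitz and have a large ellipticity ratio. We do not know whether such examples exist in low dimensions or for smooth $F$, nor whether $N-\frac1{2-\gamma}$ is the optimal threshold.

Section \ref{Sgen} contains the positive result. The counterexample is constructed in Sections \ref{Sblock}--\ref{Sop}, and its minimality is proved in Section \ref{Smin}.

\section{Mathematical set-up}

Throughout, $\alpha=2/(2-\gamma)$ and $g(t)=\gamma t^{\gamma-1}$. Equations are understood in the viscosity sense. The approximating problems of \cite{AT} are
\begin{equation}\label{Ee}
F(D^2u)=g(u)\,\Theta(\varepsilon^{-\alpha}u)\ \text{ in }\Omega,\qquad u=f\ \text{ on }\partial\Omega,
\end{equation}
where $\Theta$ is smooth and nondecreasing, vanishes near $(-\infty,0]$, and equals $1$ on $[2,\infty)$.

By \cite[Section 3]{AT}, problem \eqref{Ee} has a solution $u_\varepsilon\in C(\overline\Omega)$ lying below every supersolution $v\in C(\overline\Omega)$ with $v\ge f$ on $\partial\Omega$. (The minimum of such a $v$ and the $F$-harmonic extension of $f$ belongs to the Perron class used there.) The minimum principle gives $u_\varepsilon>0$. The right-hand side of \eqref{Ee} increases as $\varepsilon\downarrow0$, so $u_\varepsilon$ decreases. The limit $u_0$ is the solution of \eqref{main} studied in \cite[Sections 8, 9]{AT}. We call it the \emph{minimal solution}.

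We use the following notation.
\begin{itemize}
\item $\lambda_1(M)\ge\lambda_2(M)\ge\cdots$ are the eigenvalues of $M\in\operatorname{Sym}(N)$, and $\|M\|$ is its operator norm.
\item $M_{EE}$ is the restriction of the quadratic form $M$ to a subspace, or group of variables, $E$. We often use that $\lambda_i(M)\ge\lambda_i(M_{EE})$, and that $\lambda_1(M_{EE})\ge\lambda_2(M)$ if $E$ is a hyperplane.
\item $\mathcal P^+$ is the maximal Pucci operator with constants $\Lambda^{-1}$ and $\Lambda$.
\item $\rho_i=100^{-i}$ and $B^i=B_{\rho_i}(0)$.
\item $\varphi:\R\to[0,1]$ is smooth, even and supported in $[-2,2]$, with $\{\varphi=1\}=[-1,1]$.
\end{itemize}

\section{Hausdorff estimates for almost every datum}\label{Sgen}

Minimality and translation invariance force the free boundary to move at least linearly when the datum is raised. The coarea formula converts this into a measure estimate.

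\begin{theorem}[Generic Hausdorff estimate]\label{generic}
Let $F$ be uniformly elliptic with $F(0)=0$, and let $u^t$ be the minimal solution with datum $f+t$. Then
$$
\int_0^{t_1}\Hs(\FB(u^t))\,dt<\infty\qquad\text{for every }t_1>0.
$$
For a.e.\ $t>0$, the set $\{u^t>0\}$ has finite perimeter in $\Omega$, and $\Hs(\FB(u^t)\setminus\partial_{\rm red}\{u^t>0\})=0$. In particular $\FB(u^t)$ is countably rectifiable. For a.e.\ $t$ there is also a constant $C_t$ such that $|\{x\in\Omega:\dist(x,\FB(u^t))<r\}|\le C_tr$ for all $r>0$.
\end{theorem}

\begin{proof}
We first find $L$, independent of $\varepsilon$ and of $t\in[0,t_1]$, such that
\begin{equation}\label{bdry}
|u^t_\varepsilon(x)-f(\bar x)-t|\le L|x-\bar x|\qquad\text{for }x\in\overline\Omega,\ \bar x\in\partial\Omega.
\end{equation}
The upper bound is the usual barrier estimate for $F(D^2u)\ge0$. For the lower bound, extend $f$ to a positive $C^2$ function and let $d=\dist(\cdot,\partial\Omega)$. Set $v_\vartheta=(f+t)p_+^\alpha$, where $p=\vartheta-d/\varrho$ and $0\le\vartheta\le1$. Where $p>0$,
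$$
D^2v_\vartheta=p^{\alpha-2}\big[\alpha(\alpha-1)(f+t)\varrho^{-2}\,\nabla d\otimes\nabla d+O(\varrho^{-1})\big],\qquad g(v_\vartheta)\le Cp^{\alpha-2}.
$$
For small $\varrho$ we get $F(D^2v_\vartheta)>g(v_\vartheta)$ there. Hence $v_\vartheta$ cannot touch the positive function $u^t_\varepsilon$ from below in $\Omega$. Raising $\vartheta$ from $0$ to $1$ gives $u^t_\varepsilon\ge v_1$, and \eqref{bdry} follows.

Let $t'<t$ and $|e|\le(t-t')/L$. By \eqref{bdry}, $u^t_\varepsilon(\cdot+e)\ge u^{t'}_\varepsilon$ on the boundary of $\Omega\cap(\Omega-e)$. Replacing $u^{t'}_\varepsilon$ in this set by the minimum of the two functions gives a supersolution. By minimality the inequality holds inside as well, and it persists as $\varepsilon\to0$. Therefore
$$
\tau(x)=\inf\big(\{t\in[0,t_1]:u^t(x)>0\}\cup\{t_1\}\big)
$$
is $L$-Lipschitz in $\Omega$. For $0<t<t_1$ we have $\{\tau<t\}\subset\{u^t>0\}\subset\{\tau\le t\}$, so $\FB(u^t)\subset\{\tau=t\}$.

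By the coarea formula, $\int_0^{t_1}\Hs(\{\tau=t\})\,dt\le L|\Omega|$. The same formula shows that, for a.e.\ $t$, the function $\tau$ has a nonzero differential at $\Hs$-a.e.\ point of $\{\tau=t\}$. At such a point $\{u^t>0\}$ has density $1/2$. A set whose boundary has finite $\Hs$ measure has finite perimeter, and $\Hs$-almost all its points of density $1/2$ lie in its reduced boundary, which is rectifiable \cite[Chapter 5]{EG}.

Finally, the $r$-neighborhood of $\FB(u^t)$ in $\Omega$ lies in $\{|\tau-t|\le Lr\}$. This gives the last assertion wherever the monotone function $t\mapsto|\{\tau\le t\}|$ is differentiable.
\end{proof}

\section{The building block}\label{Sblock}

We begin with an informal description. A function close to $|x|^2/2$ is modified so that its minimum spreads over a piece of a hypersurface. Along this piece we dig wells of depth $a$, each containing an affine copy of the initial function. The wells fill a fixed fraction of a slab of thickness $a^{1/2}$. The geometric mean of their side lengths is $a^{1/\alpha}$, as the scaling of \eqref{main} requires. Iterating, with the coordinates permuted at each step, produces a set of codimension close to $\alpha/2=1/(2-\gamma)$. Small indefinite terms record the position of a point, and the well that contains it, in the Hessian.

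\subsection{Parameters and coordinates}

Assume \eqref{dim} and put
$$
d=\lfloor\gamma N/10\rfloor,\quad n=N-2d-5,\quad N_1=\lceil6N/(1-\gamma)\rceil,\quad n_0=\lceil1/(1-\gamma)\rceil.
$$
Then
\begin{equation}\label{sizes}
n>(1-\gamma)N,\qquad n\ge4d+n_0+2,\qquad N+2N_1\le\lfloor d/9\rfloor^2.
\end{equation}
We use positive parameters
\begin{equation}\label{order}
1\gg b\gg m\gg\nu\gg\mu\gg\ell\gg\eta\gg\iota\gg\delta\gg K^{-1}\gg\kappa\gg\Lambda^{-1},
\end{equation}
each small in terms of $N$, $\gamma$ and those preceding it. Constants such as $c_\nu,C_\nu$ depend only on $N$, $\gamma$ and the parameters up to the one indicated. The constant in a bound such as $O(m)$ or $O(\delta^2)$ depends only on the parameters preceding the one displayed. We write $o(1)$ for a quantity that the choice of $\iota,\delta,\kappa$ makes as small as we wish in terms of $b,\dots,\eta$.

Write
$$
x=(X,\omega),\quad X=(x_0,Y),\quad Y=(y,\hat y)\in\R^d\times\R^d,\quad\omega=(\zeta,z)\in\R^4\times\R^n.
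$$
Set $h=1+m$ and $a=\eta\delta^2$. Define $r>0$ by
$$
S=\operatorname{diag}\big(\sqrt{a/h},\ \delta I_{2d},\ \delta I_4,\ rI_n\big),\qquad\det S=a^{N/\alpha}.
$$
Thus $r=C_\eta\delta^p$ with $p=1+(1-\gamma)N/n\in(2-\gamma,2)$.

Let $\Pi$ be the matrix of a cyclic permutation of all $N$ coordinates, and let $T=S\Pi$. Then
\begin{equation}\label{cycle}
T^N=a^{N/\alpha}I.
\end{equation}
Call the coordinate into whose place $\Pi$ moves a given coordinate its \emph{predecessor}. By \eqref{sizes}, we can choose $\Pi$ with two properties. The predecessor of every $X$-coordinate is a $z$-coordinate. The first $n_0+2$ iterated predecessors of $x_0$ are $z$-coordinates; we call the first two of them $\xi_1,\xi_2$.

Writing $\Pi x=(x_*,Y_*,\zeta_*,z_*)$ gives a second grouping of the coordinates of $x$. Up to order,
$$
z_*=(X,\xi),\qquad\omega=(x_*,Y_*,\zeta_*,\xi),
$$
where the group $\xi$ contains $\xi_1,\xi_2$ and has at least $2d$ elements.

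\subsection{The profiles}

\begin{lemma}\label{alg}
\textup{(a)} If $j\le\lfloor i/6\rfloor^2$, there is a linear map $\mathcal B:\R^j\to\operatorname{Sym}(i)$, with values having zero diagonal, such that $\lambda_3(\mathcal B(\mathsf p))\ge c|\mathsf p|$.

\textup{(b)} If $i+j\le\lfloor i/18\rfloor^2$, there is a homogeneous cubic $\mathcal C(v;\mathsf p)$ on $\R^i\times\R^j$ such that $\lambda_3(D^2_v\mathcal C)\ge c|(v,\mathsf p)|$. It is affine in $\mathsf p$ and in each coordinate of $v$, and each of its monomials has degree at least two in $v$.
\end{lemma}

\begin{proof}
For (a), place the coordinates of $\mathsf p$ in a square matrix $Z$ of order $\lfloor i/6\rfloor$. Take three diagonal copies of $\left(\begin{smallmatrix}0&Z\\Z^\top&0\end{smallmatrix}\right)$ and pad with zeros. For (b), split $v=(v_1,v_2,v_3)$ into groups of size at least $\lfloor i/3\rfloor$ and set
$$
2\mathcal C=\langle\mathcal B(v_1,\mathsf p)v_2,v_2\rangle+\langle\mathcal B(v_2)v_3,v_3\rangle+\langle\mathcal B(v_3)v_1,v_1\rangle.
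$$
The three matrices displayed are the diagonal blocks of $D^2_v\mathcal C$.
\end{proof}

All uses of this lemma below are permitted by \eqref{sizes}. A \emph{label} is a pair $s=(s_1,s_2)$ of points in the closed unit ball of $\R^{N_1}$. Define
$$
J=J(\omega,s)=\begin{pmatrix}\mathcal B(b,\nu\omega,\nu s)&bI_d\\ bI_d&0\end{pmatrix},\qquad G=x_0+\tfrac12\langle JY,Y\rangle,\qquad P=\nabla_YG=JY.
$$
The last $d$ components of $P$ equal $by$. Also $\|J\|\le1$ and $\|J^{-1}\|\le C_b$. Let $G_0$ be defined like $G$, with $J(0,0)$ in place of $J$.

Let $q(Y)=q_1(y)+q_1(\hat y)$, where $q_1$ is smooth, $0\le q_1\le|y|^2/2$, $\{q_1=0\}=\{|y|\le\rho_9\}$, and $q_1=|y|^2/2$ for $|y|\ge2\rho_9$. Let $R(v)=v_1v_2+v_3v_4$ on $\R^4$. The profile with label $s$ is
\begin{align*}
U_s(x)&=\tfrac12x_*^2+bx_*R(\zeta_*)+W^1(Y_*;s_1)+W^2(\zeta_*,z_*;s_2),\\
W^1&=\tfrac12|Y_*|^2+b\,\mathcal C(Y_*;s_1),\\
W^2&=\tfrac12G_0^2+q(Y)+\tfrac12|\zeta_*|^2+\tfrac12|\xi|^2+b\,\mathcal C(\xi;\zeta_*,X,s_2).
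\end{align*}
On the ball of radius $4$, each of $U_s,W^1,W^2$ is nonnegative and differs by at most $5\rho_9^2$ from half the squared norm of its argument. We have $\partial_{ee}W^2=\partial_{ee}U_s=1$ for $e=x_0,\xi_1,\xi_2$. We can also write
$$
U_s=\tfrac12G_0^2+q(Y)+W,\qquad\text{with $W$ affine in $X$ and }\ |\omega|^2/4\le W\le|\omega|^2.
$$

Given $(x,s)$ and $(x',s')$, put $\dd=|x-x'|+|s-s'|$, and write $[Q]=Q(x,s)-Q(x',s')$ for any quantity $Q$. The $\zeta_*$, $Y_*$ and $\xi$ blocks of $D^2U_s$ are
\begin{equation}\label{blocks}
I+bx_*D^2R,\qquad I+bD^2_{Y_*}\mathcal C(Y_*;s_1),\qquad I+bD^2_\xi\mathcal C(\xi;\zeta_*,X,s_2).
\end{equation}
Every coordinate of $(x,s)$ appears in one of them. Hence
\begin{equation}\label{two}
\lambda_2([D^2U])\ge c_b\,\dd.
\end{equation}

\subsection{The modification}

First we increase $\partial_{00}$, the second derivative in $x_0$, near the origin. Choose a smooth $\vartheta\ge0$ with $\vartheta(t)=t^2/2$ for $|t|\le\rho_5$, $\vartheta''<1$ for $|t|>\rho_5$, and $\vartheta=0$ for $|t|\ge10\rho_5$. Set
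$$
\hat U=\tfrac12G^2+q+W+m\,\varphi(|(Y,\omega)|/\rho_5)\,\vartheta(G),\qquad V=\tfrac h2G^2+q+W.
$$
Then $\partial_{00}\hat U\le h$, with equality exactly on $\mathcal Q_s=\{|G|\le\rho_5,\ |(Y,\omega)|\le\rho_5\}$. On this set, which contains $B_{\rho_5/2}$, we have $\hat U=V$.

Next we place the wells. Let $P_j$ run over $10\delta\mathbb Z^{2d}\cap B_\iota$, and let $\omega_l=(\zeta_l,z_l)$ run over $(10\delta\mathbb Z^4\times10r\mathbb Z^n)\cap B_\iota$. There are fewer than $\delta^{-2N}$ indices. Put $\theta=\delta^{(1-\gamma)/2}$. By the choice of $N_1$, we can assign to the indices points $e_j,e_l\in B_{1/4}\subset\R^{N_1-2d}$ at mutual distance at least $4\theta$. The triple $(j,l,s)$ receives the label
$$
s^+_1=(P_j/(4\iota),e_j)+\theta s_1,\qquad s^+_2=(0,e_l)+\theta s_2.
$$
For two triples,
\begin{equation}\label{labels}
|s^+-s'^+|\ge\begin{cases}c\,(|P_j-P_{j'}|/\iota+\theta)&\text{if }(j,l)\ne(j',l'),\\ \theta|s-s'|&\text{if }(j,l)=(j',l').\end{cases}
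\end{equation}

Let $\beta$ be smooth, concave and nondecreasing, with $\beta(t)=t$ for $t\le2$ and $\beta=3$ for $t\ge4$. The functions $\Gamma^i=\beta(W^i)-3$ on $B_4$ are supported in $B_3$; extend them by zero. Let $\tilde R$ be smooth, $10\mathbb Z^4$-periodic and equal to $R$ on $B_2$. Put
$$
\tilde x=\sqrt{h/a}\;G,\qquad\tilde Y_j=\frac{Y-J^{-1}P_j}\delta,\qquad\tilde\omega_l=\Big(\frac{\zeta-\zeta_l}\delta,\frac{z-z_l}r\Big).
$$
Let $\chi_1,\dots,\chi_4$ be the cutoffs $\varphi(x_0/\varrho)\,\varphi(|Y|/\varrho)\,\varphi(|\omega|/\ell')$ with, respectively,
$$
(\varrho,\ell')=(\rho_8,3\ell),\quad(\rho_8,\ell),\quad(\rho_{10},\ell/3),\quad(\rho_{11},\ell/9).
$$
Define $\hat H_s=\hat U+w_1+w_2+w_3$, where
\begin{gather*}
w_1=6a\chi_1-\chi_2W,\qquad w_2=a\chi_3\Big(b\tilde x\tilde R(\zeta/\delta)+\sum_l\Gamma^2(\tilde\omega_l;s_2^+)\Big),\\
w_3=a\chi_4\sum_j\Gamma^1(\tilde Y_j;s_1^+).
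\end{gather*}
The $w_i$ are supported in $B^7$, and the terms of each sum have disjoint supports. On the support of $\chi_3$ we have $q=0$ and $\chi_1=\chi_2=1$, so
\begin{equation}\label{flat}
a^{-1}\hat H_s=\tfrac12\tilde x^2+b\chi_3\tilde x\tilde R+\Big(3+\chi_3\sum\Gamma^2\Big)+\Big(3+\chi_4\sum\Gamma^1\Big).
\end{equation}

Finally we add a small correction. Let $\triangle'$ be the Laplacian in $(Y,\omega)$, and let $\mathcal L=\partial_{00}+\kappa\triangle'+\kappa$. Solve
$$
\mathcal L\psi_s=-\kappa\,\varphi(4|x|)(\triangle'\hat H_s+\hat H_s)\ \text{ in }\{|x_0|<1\},\qquad\psi_s=0\ \text{ on }\{|x_0|=1\}.
$$
In this slab the spectrum of $-\mathcal L$ lies in $[1,\infty)$. This bounds the $L^2$ norms of $\psi_s$ and of its tangential derivatives by those of the right-hand side. The equation then bounds the $x_0$-derivatives. Thus $\psi_s$ and $\partial_s\psi_s$ are $O(\kappa)$ in $C^3$. The building block is $H_s=\hat H_s+\psi_s$, and
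\begin{equation}\label{lin}
\mathcal LH_s=\partial_{00}\hat H_s\quad\text{in }B_{1/4}.
\end{equation}

The block reproduces the profiles.

\begin{lemma}\label{repro}
For a triple $(j,l,s)$, let $x^c$ be the point where $\tilde x,\tilde Y_j,\tilde\omega_l$ vanish. For fixed $s$, the sets $x^c+TB_1$ are disjoint subsets of $B^7$, and $H_s\ge a/4$ on the rest of $B^7$. Moreover
$$
a^{-1}H_s(x^c+Tx)=U_{s^+}(x)+\pi(x),
$$
where the errors $\pi,\pi'$ of any two triples satisfy
\begin{equation}\label{pi}
\|\pi\|_{C^3(B_1)}\le\nu,\qquad\|\pi-\pi'\|_{C^2(B_1)}\le\nu|s^+-s'^+|.
\end{equation}
For any given $C_\eta$, we also have $D^2\pi=o(1)$ on $\{|x_*|\le C_\eta,\ |Y_*|\le1,\ |(\zeta_*,z_*)|\le1\}$.
\end{lemma}

\begin{proof}
At $x^c$ we have $\nabla_YG=P_j$, and the $y$-component $y_j$ of $x^c$ is a linear function of $P_j$ alone. Both $\nabla_\omega G(x^c)$ and $\nabla_\omega(J^{-1}P_j)$ depend only on $y_j$, and vanish with it. Expanding at $x^c$, we find that at the point $x^c+Tx$
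$$
(\tilde x,\tilde Y_j,\tilde\omega_l)=\Pi\Phi(x),\qquad\Phi(x)=x+\mathsf M(P_j)x+\mathsf R(x,s).
$$
Here $\mathsf M$ is a $C_\eta$-Lipschitz matrix function with $\mathsf M(0)=0$. The remainder $\mathsf R$ is a polynomial in $x$. Its coefficients and their $s$-derivatives are at most $C_\eta(\delta+r/\delta)=O(\theta^2)$.

By \eqref{flat}, $a^{-1}\hat H_s(x^c+Tx)=U_{s^+}(\Phi(x))$ on the sets in question. Hence $\pi=o(1)$ in $C^3$. For two triples, $\Phi-\Phi'$ is bounded by $C_\eta(|P_j-P_{j'}|+\theta^2)$, and by $C_\eta\theta^2|s-s'|$ if the indices agree. The contribution of $\psi$ to $\pi-\pi'$ is $O(\kappa)$ in the first case and $O(\kappa)|s-s'|$ in the second. Now \eqref{labels} gives \eqref{pi}.

Disjointness follows from that of the wells. On the support of $\chi_3$, the two brackets in \eqref{flat} are at least $\beta(W^2)$ and $\beta(W^1)$ in the respective wells, and equal $3$ outside them. This gives the lower bound there. Off that support, $\hat H_s=V-\chi_2W+6a\chi_1$ in $B^7$. The function $V-\chi_2W$ is nonnegative, independent of $\delta$, and vanishes only in the interior of $\{\chi_1=1\}$. Hence $\hat H_s\ge6a$ at these points.
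\end{proof}

The next lemma compares the Hessians of the block at two points.

\begin{lemma}\label{inner}
Let $|x|\le2\rho_6$, $x'\in B^4$, and $\Delta=D^2H_s(x)-D^2H_{s'}(x')$. Then $\partial_{00}H_s(x)\ge h-\mu/2$, and one of the following holds:
$$
\textup{(i)}\ \ \Delta_{00}\ge\mu/4;\qquad\textup{(ii)}\ \ \lambda_1(\Delta_{XX})\ge c_\delta\,\dd;\qquad\textup{(iii)}\ \ \mathcal LH_s(x)\ge\mathcal LH_{s'}(x').
$$
\end{lemma}

\begin{proof}
The first claim holds because $\partial_{00}w_1=O(\ell^2)$ and $\partial_{00}(w_2+w_3)=O(\delta)$. We may assume $\partial_{00}\hat H_{s'}(x')>h-\mu$, since otherwise (i) holds.

Call a point \emph{high} if it lies in $B^7$ and $|x_0|\ge\rho_{11}$. Near any other point the $w_i$ are affine in $x_0$. So if neither point is high, then $\partial_{00}\hat H_s(x)=h\ge\partial_{00}\hat H_{s'}(x')$, and \eqref{lin} gives (iii). Suppose that one of them is high. We show that
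\begin{equation}\label{goal}
\lambda_1([D_X^2\hat H])\ge a\,\dd,
\end{equation}
which gives (ii) because $[D^2\psi]=O(\kappa)\dd$.

\emph{Step 1: the function $V$.} We claim that
\begin{equation}\label{Vb}
\lambda_1([D^2_XV])\ge c_\nu\dd.
\end{equation}
We have $V_{00}=h$ and $V_{0Y}=hP$. The block $V_{yy}$ is the sum of a smooth function of $P$ and
$$
h\,\mathcal B(bG,\nu G\omega,\nu Gs).
$$
At the high point $|G|\ge\rho_{11}/2$, so $\dd\le C_b\big(|[P]|+|[(G,G\omega,Gs)]|\big)$. If $|[P]|\le c'_\nu\dd$ with $c'_\nu$ small, Lemma \ref{alg} applied to the $yy$ block gives \eqref{Vb}. Otherwise $[D_X^2V]$ has zero $00$ entry, a $0Y$ block of norm at least $c'_\nu\dd$, and norm at most $C\dd$. This again gives \eqref{Vb}.

\emph{Step 2: the terms $w_1$ and $w_2$.} As functions of $(x,s)$, the matrices $D_X^2w_1$ and $D^2_Xw_2$ have size and Lipschitz constant $O(\ell)$ and $C_\ell(\sqrt\eta+a/r)$, respectively. The latter is small because $p<2$. Hence \eqref{Vb} holds for $V+w_1+w_2$, with a smaller $c_\nu$. Also $D_X^2w_3=O(\eta)$.

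Suppose $x'\notin\mathcal Q_{s'}$. Then $\dd\ge\rho_5/4$. By compactness, the inequality $\partial_{00}\hat U(x',s')>h-\mu$ forces $D^2(\hat U-V)(x',s')$ to tend to zero with $\mu$. So \eqref{goal} follows from \eqref{Vb}.

\emph{Step 3: the term $w_3$.} Let $x'\in\mathcal Q_{s'}$ and set $\ee=\dd+|[P]|/\delta$. Since $\tilde Y_j=J^{-1}(P-P_j)/\delta$, we can write $w_3=aZ(P/\delta,x,s)$, where the derivatives of $Z$ up to third order are bounded by $C_\ell$. Hence
\begin{equation}\label{w3}
|[\partial_{00}w_3]|\le C_\ell\eta\delta^2\ee,\qquad|[\partial_0\nabla_Yw_3]|\le C_\ell\eta\delta\,\ee,\qquad\|[D_Y^2w_3]\|\le C_\ell\eta\,\ee.
\end{equation}
If \eqref{goal} fails, then $\dd>0$ and $Q=a\dd I-[D_X^2\hat H]$ is positive definite. By Step 2, $\|[D_X^2w_3]\|\ge c_\nu\dd/2$. Thus one of the points lies in the support of $\chi_4$, and $\dd\le C_\ell\eta\min(1,\ee)$. It follows that $\chi_3=1$ near both points and that $|[P]|\ge\delta\ee/2$.

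Where $\chi_3=1$, formula \eqref{flat} shows that $\hat H-w_3$ has $00$ derivative $h$ and $0Y$ derivative $hP$. So \eqref{w3} gives
$$
Q_{00}\le C_\ell\eta\delta^2\ee,\qquad\|Q_{YY}\|\le C_\ell\eta\,\ee,\qquad|Q_{0Y}|\ge\delta\ee/4.
$$
For small $\eta$ this contradicts $|Q_{0Y}|^2\le Q_{00}\|Q_{YY}\|$.
\end{proof}

\section{Iteration and comparison of generations}\label{Siter}

We now insert the block into its own wells. A \emph{cell} of generation $k$ will be a labelled set $x^c+T^kB_1$. In the \emph{units of generation $k$}, a function $v$ on such a cell is read as $a^{-k}v(x^c+T^kx)$. The symbols $|x|$ and $B^i$ then refer to this variable $x$. Any pair $(M,t)$ of a Hessian and a value, wherever it is taken, is read as $(a^{-k}(T^k)^\top MT^k,a^{-k}t)$.

The only cell of generation $0$ is $B_1$, with label $0$, and $u^{(0)}=U_0$. Suppose that $u^{(k)}$ has the form $U_s+\pi$ on each cell of generation $k$. Define $u^{(k+1)}$ by replacing it there with
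$$
(1-\chi_0)(U_s+\pi)+\chi_0H_s,\qquad\chi_0=\varphi(|x|/\rho_4).
$$
Lemma \ref{repro} provides the cells of generation $k+1$, with labels $s^+$, and the induction continues.

The functions $u^{(k)}$ converge uniformly to a function $u$. Let $\mathcal K$ be the Cantor set of points that lie in a cell of every generation. Then $u$ is smooth and positive off $\mathcal K$, and vanishes on $\mathcal K$. In the units of generation $k$,
\begin{equation}\label{lev}
\begin{gathered}
u\le\rho_7^2\ \text{ in }B^7,\qquad|x|^2/4\le u\le|x|^2\ \text{ in }B_1\setminus B^7,\\
u\ge1/4\ \text{ outside the cells of generation }k.
\end{gathered}
\end{equation}
By \eqref{pi}, $u-U_s$ is $O(m)$ in $C^2$ off $B^7$, and its Hessian is $O(m)$-Lipschitz in $(x,s)$ there. Off $B^4$ it is $O(\nu)$ in $C^2$. So \eqref{two} gives
\begin{equation}\label{tame}
\lambda_2\big(D^2u(x)-D^2u(x')\big)\ge c_b\,\dd
\end{equation}
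whenever $x,x'$ lie in cells of generation $k$, possibly different, outside their balls $B^7$.

It remains to compare a cell with the older part of the construction.

\begin{lemma}\label{old}
Let $x'$ lie in no cell of generation $k$, and let $A=D^2u(x')$ in the units of generation $k$. Then
\begin{equation}\label{gap}
\begin{gathered}
A_{ee}\le1+\nu\quad\text{for }e=x_0,\xi_1,\xi_2,\\
\lambda_2(D^2U_s(x)-A)\ge c_b\quad\text{for all $s$ and all }|x|\le\rho_2.
\end{gathered}
\end{equation}
The same holds for any matrix $A$ bounded by $C_\eta$ in the units of an earlier generation.
\end{lemma}

\begin{proof}
Let $i<k$ be the last generation with a cell containing $x'$.

\emph{Case $i\le k-2$.} In the units of generation $i$, the matrices $\pm A$ are bounded above by a diagonal matrix. Its entries are $C_\eta a/r^2$ for the $z$-coordinates and $C_\eta/\delta$ for the others. Passing to the next generation divides a diagonal entry by $a/r^2\ge\delta^{-2(1-\gamma)}$ for a $z$-coordinate, and by $h$ or $\eta$ otherwise. Along a fixed direction, $N$ consecutive factors have product $a^{N(\gamma-1)}>1$. So any product of consecutive factors is at least $\eta^N$.

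The directions $x_0,\xi_1,\xi_2$ of generation $k$ are $z$-directions in the $n_0$ preceding generations. In the units of generation $k$, their entries are thus at most $C_\eta r^2/a$ or $C_\eta\delta^{-1}(r^2/a)^{n_0}$. Hence the block of $A$ in these three directions is $o(1)$, which implies \eqref{gap}. This argument also proves the last sentence of the lemma.

\emph{Case $i=k-1$.} The cutoffs and the quantities $G,P,\tilde x,\tilde Y_j,\tilde\omega_l$ below are those of the cell containing $x'$, evaluated at $x'$. Apart from the terms $a\chi_3\Gamma^2$, the second $z$-derivatives in that cell are bounded by $C_\eta$. Therefore
\begin{equation}\label{zz}
A_{z_*z_*}=\chi_3\sum_lD^2_{z_*}\Gamma^2(\tilde\omega_l)+o(1).
\end{equation}
Since $D^2\beta(W^2)\le\beta'(W^2)D^2W^2$, the first part of \eqref{gap} follows. For the second we use the three blocks \eqref{blocks} in turn.

If $\chi_3\le1/2$, or if $|\tilde\omega_l|\ge3$ for all $l$, then $A_{\xi\xi}\le\frac23I$ and we are done. Otherwise $A_{\xi\xi}\le D_\xi^2W^2(\tilde\omega_l)+o(1)$ for some $l$. By Lemma \ref{alg} we are done if $|\tilde\omega_l|\ge1/4$.

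Let $|\tilde\omega_l|<1/4$ and $\chi_3>1/2$. By \eqref{flat}, $\|A_{\zeta_*\zeta_*}-b\chi_3\tilde xD^2R\|\le C_\eta$. As $D^2R$ has two eigenvalues of each sign, we are done unless $|\tilde x|\le C'_\eta$. In that case $G=O(\delta)$, and \eqref{flat} gives
$$
A_{Y_*Y_*}=\eta^{-1}h\,P\otimes P+\chi_4\sum_jD^2\Gamma^1(\tilde Y_j)+o(1).
$$
The first term has rank one. The second vanishes or is at most $D^2W^1(\tilde Y_j)$. Since Lemma \ref{alg} provides three positive eigenvalues, we are done unless $|\tilde Y_j|<1/4$ for some $j$.

In this last case, write $x'=x^c+T\bar x$ as in Lemma \ref{repro}. Then $\Pi\bar x=(\tilde x,\tilde Y_j,\tilde\omega_l)+o(1)$. Since $|\bar x|\ge1$, we get $|\bar x_*|\ge1/2$. By that lemma, $A_{\zeta_*\zeta_*}=I+b\bar x_*D^2R+o(1)$, and the $\zeta_*$ block gives \eqref{gap}.
\end{proof}

\section{Construction of the operator}\label{Sop}

We define $F$ so that $u$ is a solution and is approximated from above by positive supersolutions. Subject to this, we take $F$ as large as possible.

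Let $\Omega$ be the ball $B^6$ of generation $0$, and let $f=u|_{\partial\Omega}$. Let $\mathcal R_k$ be the union of the closed balls $B^2$ of generation $k$, minus the open balls $B^2$ of generation $k+1$.

Choose a smooth, radially nonincreasing $\varsigma$ that equals $2-|x|^2$ in $B_1$ and vanishes outside $B_2$. For $\varrho\in\{\rho_3,\rho_6\}$ set
$$
\phi_k^\varrho=\sum_{i=0}^kK^{i-k}\sum_{\text{cells of generation }i}\varsigma(x/\varrho),
$$
where $x$ is the variable of the cell. Each cell lies in the balls $B^7$ of its ancestors, whose terms are strictly concave there. So at a point of $\overline\Omega$ in a cell of generation $k$, in the variable of that cell,
\begin{equation}\label{phi}
K^{-1}\le\phi^\varrho_k\le4,\qquad\|D^2\phi^\varrho_k\|\le C,\qquad D^2\phi^\varrho_k\le-c_KI\ \text{ on }\begin{cases}x^\perp&\text{if }\varrho<|x|<2\varrho,\\ \R^N&\text{otherwise.}\end{cases}
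\end{equation}

Let $\tilde u_k$ equal $V+\psi_s$ in the balls $B^7$ of generation $k$, which we call its \emph{caps}, and $u$ elsewhere. In the original units, set
$$
\bar u_k=\tilde u_k+\nu a^k\phi_k^{\rho_3}.
$$
These functions are smooth and positive on $\overline\Omega$, exceed $f$ on $\partial\Omega$, and converge uniformly to $u$. By \eqref{lev}, $\bar u_k\le2u$ outside the caps. For $i\ge k$ we have $\bar u_i\le2\rho_7^2a^k$ in the balls $B^7$ of generation $k$.

The \emph{jet} of a function $v$ at $x$ is $(D^2v(x),v(x))$. Let $\mathcal J$ consist of the jets of $u$ on $\bigcup_k\mathcal R_k$, the jets of all $\bar u_k$ on $\Omega$, and the pair $(0,\infty)$, with $g(\infty)=0$. For $\jj=(M,\tau)$ and $\jj'=(A,t)$ put
$$
\Ex(\jj,\jj')=\max\{\lambda_1(M-A),\ g(t)-g(\tau)\},\qquad|\jj-\jj'|=\|M-A\|+|g(t)-g(\tau)|.
$$
By \eqref{cycle}, the matrices $a^{-k/\alpha}T^k$ form a finite set. So passing to the units of generation $k$ multiplies $\|A\|$, $g(t)$, $\Ex_+$ and $|\jj-\jj'|$ by the same factor $a^{k(1-\gamma)}$, up to a constant $C_\delta$. In particular, in all units,
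\begin{equation}\label{size}
\|A\|\le C_\kappa\,g(t)\qquad\text{for }(A,t)\in\mathcal J.
\end{equation}

Since $\Ex$ is $1$-Lipschitz in each argument, we have the following \emph{perturbation rule}. Suppose $\Ex(\jj,\jj')\ge c|\jj-\jj'|$. Move $\jj$ or $\jj'$ by at most $C\sigma$, and suppose the new pair satisfies $\Ex\ge c'\sigma$. Then the new pair satisfies $\Ex\ge c''(|\jj-\jj'|+\sigma)$, where $c''>0$ depends only on $c,c',C$.

\begin{lemma}\label{jets}
Work in the units of generation $k$. Let $\jj$ be the jet of $u$ at $x\in\mathcal R_k$, let $\jj'=(A,t)\in\mathcal J$, and let $\Delta=D^2u(x)-A$. Then
\begin{equation}\label{P}
\Ex(\jj,\jj')\ge c_\kappa|\jj-\jj'|.
\end{equation}
If $t\ge u(x)/4$, then also:
\begin{itemize}
\item[\textup{(a)}] $\lambda_1(\Delta)\ge-\kappa(u(x)-t)_+$;
\item[\textup{(b)}] $\lambda_2(\Delta)\ge0$ when $\rho_6\le|x|\le2\rho_6$;
\item[\textup{(c)}] $\lambda_1(\Delta_{XX})\ge-C_\delta\kappa$ when $|x|\le2\rho_6$.
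\end{itemize}
Finally, \textup{(d)} if $t\ge\rho_6^2/64$, then $A_{ee}\le1+O(m)$ for $e=\xi_1,\xi_2$.
\end{lemma}

\begin{proof}
If $t<u(x)/4$, then $\Ex\ge c\,g(t)$, and \eqref{P} follows from \eqref{size}. Let $t\ge u(x)/4$. By \eqref{lev}, $t\ge a\rho_2^2/16$, so $\jj'$ does not come from a cap of a later generation. There are three cases.

\emph{Case 1: $\jj'$ is $(0,\infty)$, or comes from a cap of an earlier generation, or is taken outside the cells of generation $k$.} Then $A$ satisfies \eqref{gap}. Indeed, the term $\phi^{\rho_3}_i$ lowers the Hessian except in the annuli $\rho_3<|x'|<2\rho_3$. To those annuli, and to the caps, the last sentence of Lemma \ref{old} applies. Hence $\lambda_2(\Delta)\ge c_b/2$ if $x\notin B^7$. By Lemma \ref{inner}, $\Delta_{00}\ge m/2$ if $|x|\le2\rho_6$. Since $|\jj-\jj'|\le C_\kappa$, all assertions follow.

\emph{Case 2: $\jj'$ comes from a cap of generation $k$.} Then $t\le2\rho_7^2$, so $|x|<\rho_6$. Also $A_{00}\le h-\nu$. Thus $\Delta_{00}\ge\nu/2$, which suffices.

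\emph{Case 3: all other jets.} Now $\jj'$ is the jet of $u+\sigma\phi_k^{\rho_3}$, with $0\le\sigma\le\nu$, at a point $x'$ in a cell of generation $k$. Here we use $u(x')\ge t/2\ge u(x)/8$. By \eqref{lev}, this keeps $x'$ outside the balls $B_{2\rho_3}$ of generation $k+1$. So $u=u^{(k+1)}$ near both points.

Suppose first that $\sigma=0$. If $|x|\ge\rho_6$, then \eqref{lev} gives $x'\notin B^7$, and \eqref{tame} applies. If $|x|\le2\rho_6$, then either $x'\notin B^4$ and $\Delta_{00}\ge m/2$, or Lemma \ref{inner} applies. Alternative (iii) of that lemma reads
$$
\operatorname{Tr}\big(\operatorname{diag}(1,\kappa,\dots,\kappa)\Delta\big)+\kappa(u(x)-t)\ge0,
$$
which implies \eqref{P}, (a) and (c). In all the other situations the assertions follow from $|\jj-\jj'|\le C_\kappa\dd$.

Now let $\sigma>0$. If $\rho_3<|x'|<2\rho_3$ and $|x|\le2\rho_6$, then $\dd\ge\rho_3/2$. The bounds $\Delta_{00}\ge m/2$ and \eqref{tame} absorb the perturbation, which is $O(\nu)$. Otherwise, \eqref{phi} shows that (b) and (c) persist and that
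$$
\lambda_1(\Delta)\ge c_K\sigma-\kappa(u(x)-u(x'))_+\ge\tfrac12c_K\sigma-\kappa(u(x)-t)_+.
$$
(When $x'$ is in the annulus, restrict to $x'^\perp$ and use \eqref{tame}.) This proves (a) and $\Ex\ge c_\kappa\sigma$. The perturbation rule gives \eqref{P}.

For (d), a jet with $t\ge\rho_6^2/64$ is either of the kind in Case 1, or is taken in a cell of generation $k$ outside $B^7$. There $A=D^2U_{s'}+O(m)$.
\end{proof}

In the original units, define
\begin{equation}\label{F}
F(M)=\inf_{(A,t)\in\mathcal J}\big\{g(t)+\mathcal P^+(M-A)\big\}.
\end{equation}

\begin{proposition}\label{oper}
For large $\Lambda$, the operator $F$ is uniformly elliptic and $F(0)=0$. Moreover $F(D^2u)=g(u)$ on $\bigcup_k\mathcal R_k$, and $F(D^2\bar u_k)\le g(\bar u_k)$ in $\Omega$. The following two tests hold.
\begin{itemize}
\item[\textup{(T1)}] If $\lambda_1(M)\ge\|M\|/2$, then $F(M)\ge c_\kappa\|M\|$.
\item[\textup{(T2)}] Fix $c_*>0$ before $\Lambda$. Let $\jj$ be a jet of $u$ on $\mathcal R_k$, and let $\sigma>0$. Suppose that, in the units of generation $k$, a pair $\jj_*$ satisfies $|\jj_*-\jj|\le\sigma/c_*$ and $\Ex(\jj_*,\jj')\ge c_*\sigma$ for all $\jj'\in\mathcal J$. Then $F(M)>g(\tau)$, where $(M,\tau)$ is $\jj_*$ in the original units.
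\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{size}, $g(t)+\mathcal P^+(-A)\ge0$ for large $\Lambda$. So $F(0)=0$, and $F$ inherits the ellipticity of $\mathcal P^+$. Clearly $F(A)\le g(t)$ on $\mathcal J$.

If $\jj=(M,\tau)$ and $\jj'=(A,t)$ satisfy $\Ex\ge c|\jj-\jj'|$, then
$$
\mathcal P^+(M-A)+g(t)-g(\tau)\ge\Ex/2\qquad\text{for }\Lambda\ge\Lambda(c).
$$
To see this, distinguish which term attains the maximum in $\Ex$. With \eqref{P}, this gives the equation for $u$. With \eqref{P} and the perturbation rule, it gives (T2).

For (T1), let $(A,t)\in\mathcal J$. If $\|A\|\le\|M\|/4$, then $\mathcal P^+(M-A)\ge\|M\|$. Otherwise \eqref{size} gives $g(t)+\mathcal P^+(M-A)\ge(C_\kappa^{-1}-5N/\Lambda)\|A\|\ge c_\kappa\|M\|$.
\end{proof}

\section{Minimality and dimension of the free boundary}\label{Smin}

We finish by showing that no positive supersolution passes below $u$. Let $v\in C(\overline\Omega)$ be positive, with $F(D^2v)\le g(v)$ in $\Omega$ and $v\ge f$ on $\partial\Omega$. Put $w=(u-v)_+$ in $\Omega$ and $w=0$ outside.

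The first step is a maximum principle on flat slices. A \emph{slice} of radius $\varrho\le\rho_2$ is a set $\Sigma=\{\bar x+\mathsf p:\mathsf p\in E,\ |\mathsf p|\le\varrho\}$, where $E\neq\{0\}$ is a subspace. Its relative boundary is $\partial\Sigma$. All our slices lie in the closed ball $B_{2\rho_6}$ of generation $0$.

\begin{lemma}\label{slice}
Work in the units of generation $k$, with $\mathcal R_{-1}=\emptyset$. Let $\Sigma\subset\mathcal R_{k-1}\cup\mathcal R_k$ be a slice on which $w\le u/2$, and let $0\le\epsilon\le2$. Suppose that
$$
\lambda_1\big((D^2u(x)-A)_{EE}\big)\ge-\epsilon\quad\text{for all $x\in\Sigma$ and $(A,t)\in\mathcal J$ with }t\ge u(x)/4.
$$
Then $w\le\max_{\partial\Sigma}w+\epsilon\varrho^2+\kappa$ on $\Sigma$.
\end{lemma}

\begin{proof}
We first show that $w$ has a modulus of continuity independent of $\Lambda$. In the original units, $\tilde v=u-w$ is a positive supersolution in $B^2\setminus\mathcal K$, and $\tilde v\le u\le C_\delta\dist(\cdot,\mathcal K)^\alpha$. For $x_1\in B^3\setminus\mathcal K$ consider
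$$
\underline v(x)=K_1\mathsf r^\alpha\big(1-\sqrt{|x-x_1|/\mathsf r}\,\big)_+^\alpha,\qquad0<\mathsf r\le(\tilde v(x_1)/K_1)^{1/\alpha}.
$$
For $0<|x-x_1|<\mathsf r$, the radial eigenvalue of $D^2\underline v$ is at least $\|D^2\underline v\|/2$ and at least $cK_1^{2-\gamma}g(\underline v)$. Take $K_1=C_\kappa$ large. Then the support of $\underline v$ lies in $B^2\setminus\mathcal K$, and by (T1), $\underline v$ can touch $\tilde v$ from below there only at $x_1$. Increasing $\mathsf r$ to its largest value gives
$$
\tilde v(x)\ge\tilde v(x_1)-C_\kappa\tilde v(x_1)^{1-\frac1{2\alpha}}|x-x_1|^{1/2}.
$$
So in the units of generation $k$, the $C^{1/2}$ norm of $w$ in a $c_\kappa$-neighborhood of $\Sigma$ is at most $C_\kappa$.

Now maximize
$$
w(\bar x+\mathsf p+\mathsf p')+\tfrac12(\epsilon+\kappa)|\mathsf p|^2-K_2^3|\mathsf p'|^2
$$
over $\mathsf p\in E$, $\mathsf p'\in E^\perp$ with $|\mathsf p|\le\varrho$ and $|\mathsf p'|\le1/K_2$. Here $K_2=C_\kappa$ is large, so $|\mathsf p'|<1/K_2$ at the maximum. If $|\mathsf p|=\varrho$ or $w=0$ there, the conclusion follows from the modulus of continuity.

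Otherwise, $u$ plus a quadratic polynomial touches $v$ from below at a point of $\Omega$. Let $\jj_*=(M,\tau)$ be its jet, and let $x=\bar x+\mathsf p\in\Sigma$. For large $K_2$,
$$
\tau\ge u(x)/3,\qquad\|M\|\le C_\kappa,\qquad M_{EE}\ge D^2u(x)_{EE}+(\epsilon+\kappa/2)I.
$$
Thus $\Ex(\jj_*,\jj')\ge c_\kappa$ for all $\jj'=(A,t)\in\mathcal J$. This uses the hypothesis if $t\ge u(x)/4$, and the term $g(t)-g(\tau)$ otherwise. By (T2) with $\sigma=1$, $v$ is not a supersolution, a contradiction.
\end{proof}

We use the lemma by \emph{continuation}. Consider a connected family of slices, on each of which the lemma improves $w\le u/2$ to $w\le u/4$. The slices on which $w\le u/4$ then form an open and closed subfamily. If there is one such slice, the conclusion of the lemma holds on all of them.

\begin{proposition}[Minimality]\label{minimal}
We have $v\ge u$ in $\Omega$.
\end{proposition}

\begin{proof}
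We prove by induction that
\begin{equation}\label{ind}
w\le u/4\quad\text{outside the balls $B^6$ of generation }k.
\end{equation}
For $k=0$ this is trivial. Assume it holds for $k$.

\emph{Step 1: $w\le a^k\phi_k^{\rho_6}$ outside those balls, in the original units.} On their boundaries $w\le u\le a^k$ and $\phi_k^{\rho_6}\ge1$. So if the claim fails, $w/\phi_k^{\rho_6}$ has a positive local maximum at a point $x\in\Omega\cap\mathcal R_i$, $i\le k$, at which \eqref{ind} holds.

In the units of generation $i$, a function $u-\sigma\phi_i^{\rho_6}$ with $\sigma>0$ touches $v$ from below at $x$. Let $\jj_*=(M,\tau)$ be its jet and $\jj$ that of $u$. By \eqref{ind} and \eqref{phi},
$$
\tau\ge\max\{\tfrac34u(x),\ u(x)-4\sigma\},\qquad\sigma\le K,\qquad|\jj_*-\jj|\le C_K\sigma.
$$
Let $(A,t)\in\mathcal J$. If $t<u(x)/4$ or $t\le u(x)-5\sigma$, then $g(t)-g(\tau)\ge c_K\sigma$. Otherwise, \eqref{phi} and Lemma \ref{jets}(a),(b) give $\lambda_1(M-A)\ge(c_K-5\kappa)\sigma$. Now (T2) gives a contradiction.

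In particular, in the units of generation $k$, we have $w\le4/K$ on the sphere $|x|=2\rho_6$ of each cell. Fix one such cell.

\emph{Step 2: slices in the $X$-variables.} Consider the slices of $\overline B_{2\rho_6}$ on which $\omega$ is constant, for $\omega$ in the connected set
$$
\mathcal G=\{|\omega|\le2\rho_6\}\setminus\bigcup_l\{|\tilde\omega_l|<\rho_2\}.
$$
They lie in $\mathcal R_k$, so $u\ge a\rho_2^2/4$ on them. By Lemma \ref{jets}(c), Lemma \ref{slice} applies with $\epsilon=C_\delta\kappa$. It improves $w\le u/2$ to
\begin{equation}\label{walls}
w\le4/K+C_\delta\kappa\le a\rho_7^2\le u/4.
\end{equation}
The slices with $|\omega|=2\rho_6$ are single points of the sphere, where this bound is known. By continuation, \eqref{walls} holds at all points of $\overline B_{2\rho_6}$ with $\omega\in\mathcal G$.

\emph{Step 3: segments across the wells.} Fix $l$ and consider the column $\mathcal Z=\{|X|\le\rho_6,\ |\tilde\omega_l|\le\rho_2\}$. From here on, use the units and coordinate names of generation $k+1$. Let $e$ be $\xi_1$ or $\xi_2$; it is one of the coordinates of $\tilde\omega_l$.

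Take the segments of radius $\rho_2$ in direction $e$, centered on $\mathcal Z\cap\{e=0\}$, that miss the balls $B_{\rho_6/2}$ of generation $k+1$. Their centers form a convex set with finitely many disjoint interior balls removed, so the family is connected. By \eqref{walls}, $w\le\rho_7^2$ at all endpoints. The same bound holds on the whole of any segment whose center has $|\tilde\omega_l|=\rho_2$. On every segment $u\ge\rho_6^2/16$, so Lemma \ref{jets}(d) covers all the jets that occur in Lemma \ref{slice}.

If a segment meets a ball $B_{1/2}$ of generation $k+1$, then $\partial_{ee}u\ge1-O(m)$ along it. Lemma \ref{slice} applies with $\epsilon=O(m)$, and its conclusion is $w\le\rho_7^2+O(m)\le u/4$. On any other segment $u\ge1/16$, and $\partial_{ee}u=\chi_3+o(1)$ as in \eqref{zz}. The lemma applies with $\epsilon=2$, and its conclusion is $w\le3\rho_2^2\le u/4$. By continuation, $w\le u/4$ on all these segments.

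Every point of $\mathcal Z$ outside the balls $B^6$ of generation $k+1$ lies on such a segment, for $e=\xi_1$ or for $e=\xi_2$. Together with Step 2, this proves \eqref{ind} for $k+1$.

Step 1 now holds for every $k$, and $w\le u\le a^k$ in the remaining balls. Hence $w\le4a^k$ everywhere, for every $k$, and $w=0$.
\end{proof}

\begin{theorem}[Failure of the Hausdorff estimate]\label{counter}
Let $0<\gamma<1$, and let $N$ and $\mathfrak s$ satisfy \eqref{dim}. There are a uniformly elliptic $F:\operatorname{Sym}(N)\to\R$ with $F(0)=0$, a ball $\Omega\subset\R^N$, and a positive $f\in C^\infty(\partial\Omega)$ with the following property. The minimal solution $u_0$ of \eqref{main} is smooth where it is positive, and $\FB(u_0)=\{u_0=0\}$ is a Cantor set of Hausdorff dimension greater than $\mathfrak s$.

In particular, $\Hs(\FB(u_0)\cap B_\varrho(x))=\infty$ for every $x\in\FB(u_0)$ and $\varrho>0$, and the reduced free boundary is empty.
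\end{theorem}

\begin{proof}
Take $F$, $\Omega$ and $f$ as in Section \ref{Sop}. Each $u_\varepsilon$ is positive and satisfies $F(D^2u_\varepsilon)\le g(u_\varepsilon)$. So $u_\varepsilon\ge u$ by Proposition \ref{minimal}. For fixed $k$, the function $\bar u_k$ is a supersolution of \eqref{Ee} once $2\varepsilon^\alpha\le\min\bar u_k$. Then $u_\varepsilon\le\bar u_k$. Letting $\varepsilon\to0$ and then $k\to\infty$ gives $u_0=u$, so $\FB(u_0)=\mathcal K$.

Every cell contains the same number $\mathcal N$ of cells of the next generation. Up to constants independent of $\delta$,
$$
\mathcal N\approx\delta^{-2d-4}r^{-n}\approx a^{1/2}/\det S=a^{\frac12-\frac N\alpha}.
$$
By \eqref{cycle}, when $N$ divides $k$ the cells of generation $k$ are $\mathcal N^k$ disjoint balls of radius $a^{k/\alpha}$. A ball of that radius meets a bounded number of them. Giving equal mass to the cells of each generation, the mass distribution principle yields
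$$
\dim_{\mathcal H}\mathcal K=\frac{\alpha\log\mathcal N}{\log(1/a)}\ \longrightarrow\ N-\frac\alpha2=N-\frac1{2-\gamma}\qquad\text{as }\delta\to0.
$$
The part of $\mathcal K$ in any cell has the same dimension. We choose $\delta$ in \eqref{order} so small that this dimension lies in $(\mathfrak s,N)$. Then $\mathcal K$ is Lebesgue null, so the reduced free boundary is empty.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} H. W. Alt and D. Phillips, \emph{A free boundary problem for semilinear elliptic equations}, J. Reine Angew. Math. 368 (1986), 63--107.

\bibitem{AT} D. J. Ara\'ujo and E. V. Teixeira, \emph{Geometric approach to nonvariational singular elliptic equations}, Arch. Ration. Mech. Anal. 209 (2013), 1019--1054; arXiv:1201.4055.

\bibitem{ATU} D. J. Ara\'ujo, R. Teymurazyan and J. M. Urbano, \emph{Geometric properties of free boundaries in degenerate quenching problems}, arXiv:2402.11536.

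\bibitem{Chu} B. Chu, \emph{On singular sets of fully nonlinear uniformly elliptic equations}, arXiv:2608.18217.

\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem{FY} X. Fern\'andez-Real and H. Yu, \emph{Generic properties in free boundary problems}, arXiv:2308.13209.

\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. Inst. Hautes \'Etudes Sci. 132 (2020), 181--292.

\bibitem{NV} N. Nadirashvili and S. Vl\u adu\c t, \emph{Nonclassical solutions of fully nonlinear elliptic equations}, Geom. Funct. Anal. 17 (2007), 1283--1296.

\bibitem{P} D. Phillips, \emph{Hausdorff measure estimates of a free boundary for a minimum problem}, Comm. Partial Differential Equations 8 (1983), 1409--1454.

\bibitem{T} R. Teymurazyan, \emph{Rectifiability of free boundaries in singular diffusion problems}, arXiv:2606.28209.

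\bibitem{WY} Y. Wu and H. Yu, \emph{On the fully nonlinear Alt--Phillips equation}, Int. Math. Res. Not. 2022, no. 11, 8540--8570.

\bibitem{Z} A. Zahl, \emph{Free boundary regularity for non-convex fully nonlinear Alt--Phillips problems}, arXiv:2608.01508.

\end{thebibliography}

\end{document}
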